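\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\title{Trajectories of Brownian hard spheres\\ in an expanding cloud}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\pa{\partial}
\def\ph{\varphi}
\def\om{\omega}
\def\ka{\kappa}
\def\wt{\widetilde}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\mm{\mathsf{m}}
\def\bp{\mathbf{p}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\def\pf{\noindent{\bf Proof.} }
\def\qed{\hfill $\Box$\medskip}

\begin{document}
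\maketitle

\begin{abstract}
We consider $n$ Brownian hard spheres in $\RR^d$, $d\ge2$, at a small volume fraction that stays fixed as $n\to\infty$. The spheres start in equilibrium in a convex trap, which is removed at time zero. We first show that their density converges, with a rate, to the solution of $\pa_t\rho=\Delta P(\rho)$, where $P$ is the pressure of the hard sphere gas. We then show that the trajectories of any fixed number of spheres converge in law in $C[0,\infty)$ to independent copies of a diffusion. Its diffusivity is the equilibrium self-diffusion coefficient at the local density, and it has a drift produced by the collisions.
\end{abstract}

\section{Introduction}\label{S:intro}

Place a patch of pollen on still water and let it spread. If the grains cover a positive fraction of the surface, each one is continually running into its neighbors, and we expect two effects. The patch should spread faster than the diffusion equation predicts, because collisions add to the pressure. A single grain should diffuse more slowly than a free one, because its neighbors are in the way.

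Swanson \cite{Sw} asks what the trajectories of such grains look like. He answers the question for point particles on the line, where a collision is only a relabeling and the trajectories are order statistics. In this paper we treat spheres of positive size in dimension $d\ge2$, where there is no such reduction to independent particles.

We need a few equilibrium notions. A \emph{configuration} is a subset $\eta$ of $\RR^d$ whose points are at distance at least $1$ from each other. Let $G_z$ be the hard sphere Gibbs measure with small activity $z=e^\mu$, and let $p(\mu)$ be its pressure. If $v$ is the volume of the unit ball, then $p=z-vz^2/2+\cdots$ is a convergent power series in $z$ (see \cite{Ru}, Chapter 4). The density is $\rho=p'(\mu)$, and we write $P(\rho)=p(\mu)$ and
\[
D(\mu)=P'(\rho)=p'(\mu)/p''(\mu)=1+vz+O(z^2).
\]

Let $G_z^0$ be the law of the other spheres as seen from a sphere at the origin, that is, $G_z$ conditioned to have no point in the unit ball. Call $\chi(\eta)$ a \emph{test function} if it depends only on the points in some ball and is a Lipschitz function of the positions of the points, also as they enter or leave that ball. The self-diffusion coefficient is
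\begin{equation}\label{a_def}
a(z)=\inf_\chi G_z^0\Big[\Big|e-\sum_{x\in\eta}\nabla_x\chi\Big|^2+\sum_{x\in\eta}|\nabla_x\chi|^2\Big],
\end{equation}
where $e$ is a unit vector and the infimum is over test functions.

Now fix a concave function $\mu_0\in C^\infty(\RR^d)$ whose derivatives of each order $\ge2$ are bounded. We assume that $e^{\mu_0}$ is integrable and that $e^{\mu_0}\le z_*$, a small constant. For example, $e^{\mu_0}$ may be a small multiple of a Gaussian density. Let $M=\int p'(\mu_0)\,dx$ and define $L$ by $ML^d=n$. Let $X=(X_1,\ldots,X_n)$ be the Brownian motion with generator $L^2\Delta$ and normal reflection in the Lipschitz domain
\[
\Omega_n=\{x\in\RR^{dn}:|x_i-x_j|>1\text{ for }i\ne j\};
\]
see \cite{ST}. We take $X(0)$ to have density proportional to $\prod_ie^{\mu_0(x_i/L)}$ on $\Omega_n$, and we set $Y_i=X_i/L$. Thus the $Y_i$ are the centers of spheres of diameter $1/L$. They start as iid points conditioned not to overlap, which is equilibrium in the trap $-\mu_0$, and away from collisions they move with generator $\Delta$. The volume fraction does not depend on $n$.

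The limiting density is described by the following lemma, which is proved in the appendix.

\begin{lemma}\label{L:pde}
If $z_*$ is small enough, depending only on $d$, then
\begin{equation}\label{mu_eq}
\pa_t\mu=D(\mu)\Delta\mu+|\nabla\mu|^2,\qquad\mu(0,\cdot)=\mu_0,
\end{equation}
has a smooth solution on $[0,\infty)\times\RR^d$ which is concave in $x$ and satisfies $e^\mu\le z_*$. On each bounded time interval,
\[
\mu\le C-c|x|,\quad|\nabla\mu|\le C(1+|x|),\quad|\nabla^2\mu|\le C,\quad|\nabla^3\mu|\le C(1+|x|)^C.
\]
\end{lemma}

We write $\rho(t,x)=p'(\mu(t,x))$ and $a(t,x)=a(e^{\mu(t,x)})$. Then \eqref{mu_eq} says that
\begin{equation}\label{rho_eq}
\pa_t\rho=\dv(\rho\nabla\mu)=\Delta P(\rho).
\end{equation}
Our first result identifies the motion of the cloud.

\begin{thm}\label{T:density}
Let $d\ge2$ and $\delta\in(0,1)$. There exists $z_*=z_*(d,\delta)>0$ such that, for every $\mu_0$ as above, every $T>0$, and every $\ph\in C_c(\RR^d)$,
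\[
\sup_{t\le T}E\bigg|\frac1n\sum_{i=1}^n\ph(Y_i(t))-\frac1M\int\ph(x)\rho(t,x)\,dx\bigg|^2\le CL^{\delta-2},
\]
where $C$ does not depend on $n$.
\end{thm}

Our main result identifies the motion of the individual spheres. By the diffusion with generator
\begin{equation}\label{generator}
\mathcal A_t\ph=\rho^{-1}\dv(\rho a\nabla\ph)-\nabla\mu\cdot\nabla\ph
\end{equation}
we shall mean a continuous Markov process $Z$ such that $Z(t)$ has density $\rho(t,\cdot)/M$ and, for each $s\ge0$ and bounded $g_s$, the function $g(t,x)=E[g_s(Z(s))\mid Z(t)=x]$ is a weak solution for $t\ge s$ of the forward equation
\begin{equation}\label{forward}
\pa_t(\rho g)=\dv(\rho a\nabla g+\rho g\nabla\mu),\qquad\int_s^T\!\!\int\rho|\nabla g|^2<\infty\text{ for all }T.
\end{equation}
By Lemma \ref{L:unique}, this determines the law of $Z$.

\begin{thm}\label{T:main}
Under the assumptions of Theorem \ref{T:density}, the diffusion $Z$ exists. For each fixed $k$, the processes $(Y_1,\ldots,Y_k)$ converge in law in $C([0,\infty);\RR^{dk})$ to $k$ independent copies of $Z$.
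\end{thm}

\begin{remark}
Formally,
\[
dZ=\sqrt{2a}\,dW+\big(\nabla a-(D-a)\nabla\log\rho\big)\,dt.
\]
Without collisions, $a=D=1$ and the drift vanishes. For hard spheres, $0<a<1<D$ (see Lemma \ref{L:flux}), so the last term pushes the sphere toward lower density, as anticipated in \cite{Sw}. On the line one has $a=0$, and \eqref{generator} reduces to the differential equation for the quantiles in Lemma 1.1 of \cite{Sw}, up to the normalization of time.
\end{remark}

\begin{remark}
We expect both theorems to hold without concavity, but we have not proved this. Concavity means that the velocity field $-\nabla\mu$ never brings two points closer together. Apart from the bounds in Lemma \ref{L:pde}, we use it only to fix the sign of one collision term; see Section \ref{S:outline}.
\end{remark}

Colliding Brownian particles on the line go back to Harris \cite{Ha}. For hard rods, \eqref{rho_eq} was derived by Rost \cite{Ro}, and its large deviations were studied in \cite{GNP}. Varadhan \cite{Va} derived it for smooth repulsive potentials in one dimension. Uchiyama \cite{Uc} extended this to higher dimensions under an assumed moment bound on the evolution. For hard spheres with $d\ge2$, the equation is standard in the physics literature (see \cite{GVB}), and Bruna and Chapman \cite{BC} obtained its first order in the volume fraction by matched asymptotics. We know of no published proof at fixed positive volume fraction.

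For a tagged particle in equilibrium, the method of Kipnis and Varadhan \cite{KV} gives a Brownian limit. Osada \cite{Os1,Os2} proved this for hard cores, characterized the diffusivity variationally, and showed that it is positive when $d\ge2$. That method requires stationarity. Out of equilibrium, the closest result to Theorem \ref{T:main} is Rezakhanlou's propagation of chaos for symmetric exclusion \cite{Re}, which rests on Quastel's equation for colors \cite{Qu}. There the unlabeled density solves the linear heat equation and the invariant measures are products. There are also one-dimensional results \cite{Gr,JLS}.

We use Yau's relative entropy method \cite{Ya} in a quantitative form. Quantitative versions for exclusion processes are due to Jara and Menezes \cite{JM} and to Landim and Sethuraman \cite{LS}. Those arguments rely on the ability of particles to rearrange within a box. Hard spheres need not have this ability, since they can block one another even at very low density (compare \cite{Ka}). Our main task is to get around this.

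\section{Local Gibbs measures}\label{S:gibbs}

Fix $T$ and $\delta$, and let $\theta=\delta/3$. Constants $C,c>0$ may change from line to line and do not depend on $L$, which is assumed large. We write $\eta+y$ and $\om-y$ for the addition and removal of a point, and $\tau_y\eta=\{x-y:x\in\eta\}$. The \emph{free set} of $\eta$ is $\Phi(\eta)=\{y:\dist(y,\eta)>1\}$. Let $Q_q=q+[0,1)^d$ for $q\in\ZZ^d$, and let $\lambda$ be the measure on finite configurations which equals $dx/m!$ on $\Omega_m$.

We allow the activity to be a function $z(\cdot)\le z_*$. The measure $G_z$ is characterized by the Georgii--Nguyen--Zessin identity
\begin{equation}\label{GNZ}
G_z\Big[\sum_{y\in\om}u(y;\om-y)\Big]=G_z\Big[\int_{\Phi(\eta)}z(y)u(y;\eta)\,dy\Big].
\end{equation}
If $z$ is integrable, then $G_z$ is proportional to $\prod_{x\in\om}z(x)\,\lambda(d\om)$. It is invariant for the birth-and-death process in which points die at rate $1$ and are born in $\Phi(\om)$ at rate $z(y)\,dy$; see \cite{FFG} for the construction.

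Let $r_0=10\sqrt d$. The \emph{clusters} of a configuration are its connected components when points at distance at most $r_0$ are joined. Let $N_k$ be the number of points in clusters of more than $k$ points. The following estimates are of a standard kind, and are proved in the appendix.

\begin{lemma}\label{L:static}
Given $A>0$, the following hold if $z_*$ is small enough.
\begin{enumerate}[(i)]
\item Birth-and-death processes $\om_s,\om_s'$ with activities $z,z'$ can be coupled so that, for every $x$, the sum $V_x(s)=\sum_{u\in\om_s\triangle\om'_s}e^{-|u-x|}$ satisfies
\[
EV_x(s)\le e^{-s/2}V_x(0)+2\int|z-z'|(u)e^{-|u-x|}\,du.
\]
The measures $G_z,G_{z'}$ can be coupled so that $EV_x$ is at most the last term.
\item Suppose $z$ is integrable and $|F(\eta+y)-F(\eta)|\le\delta_q$ for $y\in Q_q\cap\Phi(\eta)$. Then $\log G_z[e^{F-G_zF}]\le C\sum_q\delta_q^2$.
\item For $k\ge1$, we have $\log G_z[e^{N_k}]\le e^{-Ak}\int z$. The probability that a set $U$ meets a cluster of more than $k$ points is at most $|U|e^{-Ak}$.
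\item Under $G_z$, the variance of $\sum_{x\in\om}\ph(x)$ is at most $C\int\ph^2z$. For constant $z$, the measure $G_z$ is mixing under translations.
\end{enumerate}
\end{lemma}

With $C_0=C_0(d)$ the constant in Lemma \ref{L:crack} below, we set
\begin{equation}\label{K_def}
K=\lfloor\theta\log L/(2C_0)\rfloor,\qquad A=5C_0/\theta,
\end{equation}
so that $e^{-AK}\le L^{-2}$. A cluster is \emph{large} if it has more than $K$ points.

Let $z_t(y)=e^{\mu(t,y/L)}$ and $\psi_t=G_{z_t}$. Let $f_t$ be the density of $X(t)$, and write the law of the unlabeled configuration as $\nu_t=h_t^2\psi_t$, with $h_t\ge0$. Define
\[
H(t)=\psi_t[h_t^2\log h_t^2],\qquad\cE(t)=\psi_t\Big[\sum_{x\in\om}|\nabla_xh_t|^2\Big].
\]
We will often use the entropy inequality $\nu_t[F]\le H(t)+\log\psi_t[e^F]$. For example, it gives
\begin{equation}\label{Nk}
\nu_t[N_k]\le H(t)+Ce^{-Ak}L^d.
\end{equation}
Both theorems rest on the next estimate, whose proof is completed in Section \ref{S:blocks}.

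\begin{thm}\label{T:entropy}
We have $\ \sup_{t\le T}H(t)+L^2\int_0^T\cE(t)\,dt\le CL^{d-2+\delta}$.
\end{thm}

Let $\eta_i(t)=\{X_j(t)-X_i(t):j\ne i\}$. A function of $\eta$ is \emph{local} if it depends only on the points in some ball.

\begin{corollary}\label{C:loceq}
If $\ph\in C_c(\RR^d)$ and $\chi$ is bounded, measurable and local, then for $t\le T$,
\[
E\bigg|\frac1n\sum_i\ph(Y_i(t))\chi(\eta_i(t))-\frac1M\int\ph\,\rho\,G^0_{e^\mu}[\chi]\,dx\bigg|^2\le CL^{\delta-2}.
\]
In particular, Theorem \ref{T:density} holds.
\end{corollary}

\pf Let $F$ be the sum. Lemma \ref{L:static}(ii) shows that $\psi_t[\exp(c(F-\psi_tF)^2/L^d)]\le2$. Hence $\nu_t[(F-\psi_tF)^2]\le CL^d(H(t)+1)$. Since $|\nabla z_t|\le C/L$, \eqref{GNZ} and Lemma \ref{L:static}(i) give $\psi_tF=L^d\int\ph\rho\,G^0_{e^\mu}[\chi]\,dx+O(L^{d-1})$. \qed

\section{Properties of the limit process}\label{S:limit}

In this section, $z\le z_*$ is a positive constant. A \emph{field} $\xi(\eta)$ consists of a vector $\xi_0\in\RR^d$ for the tagged sphere and a vector $\xi_x\in\RR^d$ for each $x\in\eta$. Let $\cH$ be the Hilbert space of fields with
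\[
\|\xi\|^2=G_z^0\Big[|\xi_0|^2+\sum_{x\in\eta}|\xi_x|^2\Big]<\infty.
\]
We identify $\bp\in\RR^d$ with the field $(\bp,0)$. The gradient of a test function is the field $\nabla\chi$ with components $\nabla_x\chi$ and $\nabla_0\chi=-\sum_x\nabla_x\chi$. Let $\cG\subset\cH$ be the closure of these gradients. By \eqref{a_def} and rotation invariance, $\dist(\bp,\cG)^2=a|\bp|^2$. Polarizing, we find that
\begin{equation}\label{projection}
\xi\in\bp+\cG\ \text{ and }\ \xi\perp\cG\quad\text{imply}\quad G_z^0[\xi_0]=a\bp.
\end{equation}
As an infimum of continuous functions of $z$, the coefficient $a$ is measurable.

We next construct a flow of the tagged sphere around its neighbors. Fix a smooth $\vartheta:[0,\infty)\to[0,1]$ with $\vartheta=1$ on $[0,2]$ and $\vartheta=0$ on $[3,\infty)$. Note that $|\vartheta'|^2\le C\vartheta(1-\vartheta)$. For a cluster $S$ with barycenter $x_S$, let
\[
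\Psi_S(y)=y+\vartheta(\dist(y,S))(x_S-y).
\]
Fix a coordinate vector $e$, and let $e+J_S$ be the corresponding row of the cofactor matrix of $\nabla\Psi_S$. By Piola's identity, $\dv J_S=0$. Also $|J_S|\le C|S|^{d-1}$, and $J_S$ vanishes beyond distance $3$ from $S$. Since $d\ge2$, we have $J_S=-e$ within distance $2$ of $S$. Let
\[
J(y;\eta)=e+\sum_SJ_S(y),
\]
and write $J$ also for the field $(J(0;\eta),0)$.

\begin{lemma}\label{L:flux}
We have $\|J\|\le C$, $J\perp\cG$, and $G_z^0[J_0]=(z/\rho)e$. Moreover, $c\le a(z)<1$. The constants do not depend on $z$.
\end{lemma}

\pf The bound on $\|J\|$ follows from Lemma \ref{L:static}(iii). Each $J_S$ has compact support and zero divergence, so $\int J_S\,dy=0$. By translation invariance, $G_z[J(0;\eta)]=e$. Since $J$ vanishes outside $\Phi(\eta)$ and $G_z(0\in\Phi)=\rho/z$, this gives the mean.

For a test function $\chi$, the quantity $J(y;\eta)\cdot\nabla_y\chi(\tau_y\eta)$ is the divergence of a stationary integrable vector field. It therefore has mean zero, which is to say $J\perp\cG$. Hence $1\le z/\rho=\langle J,e+\nabla\chi\rangle\le C\|e+\nabla\chi\|$, so that $a\ge c$.

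Finally, take $\chi=\sum_{x\in\eta}\ph(x)$. Then $-\langle e,\nabla\chi\rangle$ is the integral of $e\cdot\nabla\ph$ against the intensity of $G_z^0$. This intensity vanishes on the unit ball and is positive outside it, so the integral is nonzero for some $\ph\in C_c^\infty$. Thus $a<1$. \qed

\begin{lemma}\label{L:unique}
For given $g(s,\cdot)$, there is at most one bounded weak solution of \eqref{forward}. The same holds for the $k$-particle equation
\begin{equation}\label{forward_k}
\pa_t(\rho^{\otimes k}g)=\sum_{i=1}^k\dv_i\big(\rho^{\otimes k}[a(t,x_i)\nabla_ig+g\nabla\mu(t,x_i)]\big),\quad\int_s^T\!\!\int\rho^{\otimes k}|\nabla g|^2<\infty.
\end{equation}
\end{lemma}

\pf Let $g$ be the difference of two solutions of \eqref{forward}. Locally, $g\in L^2H^1$ and $\pa_tg\in L^2H^{-1}$. We may therefore test with $g\ph$, where $0\le\ph\in C_c^\infty$. Using \eqref{rho_eq},
\[
\frac12\frac d{dt}\int\rho g^2\ph=-\int\rho a|\nabla g|^2\ph-\int\rho\Big(ag\nabla g+\frac12g^2\nabla\mu\Big)\cdot\nabla\ph.
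\]
Letting $\ph\uparrow1$ with $\|\nabla\ph\|_\infty\to0$ gives $g=0$. The proof for general $k$ is the same. \qed

\section{Outline of proof of the entropy estimate}\label{S:outline}

The derivative of $H$ contains an integral over the configurations in which two spheres touch. This term is not controlled by the entropy, because a nearly jammed cluster may have a huge collision rate. In an expanding flow, however, the term has a favorable sign. We may therefore discard it near large clusters, and we need to evaluate it only elsewhere.

There are three steps. In Section \ref{S:rep}, we use the birth-and-death process to write the entire entropy production in terms of the position $y$ of one sphere given the others. In Section \ref{S:crack}, we extend $y\mapsto h(\eta+y)$ into the region occupied by small clusters, by opening cracks in them. This makes the ordinary Poincar\'e inequality available on any cube that avoids the large clusters. In Section \ref{S:blocks}, we partition space into such cubes, with the partition depending on the configuration. Each cube contributes a bounded error and a quadratic fluctuation, and both are controlled by $H$.

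For Theorem \ref{T:main}, the usual bound $H=o(L^d)$ would not be enough. About $L^{d-1}$ spheres could form a wall across the cloud and confine the tagged sphere. Theorem \ref{T:entropy} and \eqref{Nk} show that the large clusters contain too few spheres for this.

\section{A birth-and-death representation}\label{S:rep}

Fix $t$ and drop it from the notation. If $y\in\pa\Phi(\eta)$ is at distance $1$ from $x\in\eta$, let
\[
\sigma(dy;\eta)=-\frac L2\big(\nabla\mu(y/L)-\nabla\mu(x/L)\big)\cdot(y-x)\,dS(y),
\]
where $dS$ is surface measure on $\pa\Phi(\eta)$. By Lemma \ref{L:pde}, $0\le\sigma\le C\,dS$. This is where concavity enters. Let $b(x)=[(1-D(\mu))\Delta\mu](x/L)$, and define $F=\sum_qF_q$, where
\[
F_q(\eta)=\int_{Q_q}z(y)\,\sigma(dy;\eta)-\sum_{x\in\eta\cap Q_q}b(x).
\]
Then $|F_q|\le Ce^{-c|q|/L}$, and $F_q$ depends only on the points within distance $1$ of $Q_q$. With $P_s$ the birth-and-death semigroup for $z$, define
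\[
\gamma(y;\eta)=\int_0^\infty\big(P_sF(\eta+y)-P_sF(\eta)\big)\,ds,\qquad\ka(dy;\eta)=\sigma(dy;\eta)+\gamma(y;\eta)1_{\Phi(\eta)}\,dy.
\]
By Lemma \ref{L:static}(i), adding $y$ changes $P_sF_q$ by at most $C\|F_q\|_\infty e^{-s/2-|y-q|}$. A mixed second difference in $x$ and $y$ is at most twice the geometric mean of the two corresponding bounds. Hence
\begin{equation}\label{gamma}
|\gamma(y;\eta)|\le Ce^{-c|y|/L},\qquad|\gamma(y;\eta+x)-\gamma(y;\eta)|\le Ce^{-|x-y|/4}.
\end{equation}

\begin{prop}\label{P:rep}
For almost every $t$,
\begin{equation}\label{production}
H'+4L^2\cE=-\psi\Big[\int z(y)\big(h(\eta+y)^2-h(\eta)^2\big)\,\ka(dy;\eta)\Big].
\end{equation}
Moreover, uniformly for $t\le T$ and $|q|\le CL\log^2L$,
\begin{equation}\label{centered}
|\psi[\ka(Q_q)]|\le L^{-1+o(1)}.
\end{equation}
\end{prop}

\pf Let $\Xi$ be the normalizing constant of $\psi$, and let $\beta=(\nabla\log z(x_i))_{i\le n}$. Then
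\[
H=\int f\log f-\nu\Big[\sum_x\log z(x)\Big]+\log(n!\,\Xi),\qquad4\cE=\int f|\nabla\log f-\beta|^2.
\]
The density $f$ solves the Neumann heat equation, is bounded, and has moments of all orders. Differentiating gives
\[
H'+4L^2\cE=L^2\int(|\beta|^2f-\beta\cdot\nabla f)-(\nu-\psi)\Big[\sum_x\pa_t\mu(x/L)\Big].
\]
The face $\{|x_i-x_j|=1\}$ has inward normal $(x_i-x_j,x_j-x_i)/\sqrt2$, and its surface measure is $\sqrt2\,dS(x_i)$ times Lebesgue measure in the other variables. By the divergence theorem, the first term on the right equals
\[
\nu\Big[\sum_x(\Delta\mu+|\nabla\mu|^2)(x/L)\Big]-\psi\Big[\int z(y)h(\eta+y)^2\,\sigma(dy;\eta)\Big].
\]
The same computation shows that this expression vanishes when $h=1$ and $\nu=\psi$. Subtracting, and using \eqref{mu_eq}, we obtain
\[
H'+4L^2\cE=-\psi\Big[\int z(y)\big(h(\eta+y)^2-h(\eta)^2\big)\,\sigma(dy;\eta)\Big]-(\nu F-\psi F).
\]
Applying the birth-and-death generator to $\int_0^\infty(P_sF-\psi F)\,ds$ gives
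\begin{equation}\label{poisson}
F(\om)-\psi F=\sum_{y\in\om}\gamma(y;\om-y)-\int_{\Phi(\om)}z(y)\gamma(y;\om)\,dy.
\end{equation}
Multiplying by $h(\om)^2$ and using \eqref{GNZ} proves \eqref{production}.

For \eqref{centered}, we freeze $z$, $D(\mu)$ and $\nabla^2\mu$ at their values at $q$, in both $\psi$ and $\ka$. In the definition of $\gamma$ on $Q_q$, the terms $P_sF_{q'}$ with $s$ or $|q'-q|$ larger than $\log^2L$ contribute $O(L^{-1})$ in total. By Lemmas \ref{L:pde} and \ref{L:static}(i), freezing changes the mean of each remaining term, and of $\sigma(Q_q)$, by at most $L^{-1+o(1)}$. It therefore suffices to show that the frozen mean is zero.

Let $w=-\Delta\mu$, and let $\rho_2$ be the pair correlation function at contact. The virial identity states that $p-p'=v\rho_2/2$. (It follows by differentiating, at $r=1$, the pressure $r^{-d}p(\mu+d\log r)$ of spheres of diameter $r$.) Averaging the frozen quadratic form over the unit sphere, we get, at any small activity $e^m$,
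\[
e^mG_{e^m}[\sigma(Q_0)]=wv\rho_2/2=w(p-p')(m).
\]
Thus $G_{e^m}[F_0]=w[ze^{-m}(p-p')(m)-(D-1)p'(m)]$. Since $Dp''=p'$, the derivative of this at $m=\log z$ is $-w(p-p')$.

We can also compute the derivative from \eqref{poisson}, applied to $F_0$ with its own kernel $\gamma_0$. Taking expectations under $G_{e^m}$ gives
\[
G_{e^m}[F_0]-G_z[F_0]=(e^m-z)\,G_{e^m}\Big[\int_\Phi\gamma_0\,dy\Big].
\]
By translation invariance, the derivative is therefore $zG_z[\int_{Q_0\cap\Phi}\gamma\,dy]$. Hence $zG_z[\ka(Q_0)]=w(p-p')-w(p-p')=0$. \qed

\section{An extension through small clusters}\label{S:crack}

Let $S$ be a union of clusters of $\eta$. To \emph{open cracks} of widths $s_1,\ldots,s_d\in[0,4]$ through a point $o$ in $S$ is to move each $x\in S$ to
\[
x+\sum_{i=1}^ds_i\sgn(x_i-o_i)\,e_i.
\]
We will use three properties of this operation.
\begin{enumerate}[(a)]
\item The result is a configuration. Distances within a cluster do not decrease, and different clusters stay more than $r_0-8\sqrt d>1$ apart. This remains true if different clusters are given different cracks.
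\item No point gets closer to $o$.
\item If $s_i\ge3$ for some $i$, the moved points are at distance at least $2$ from every $y$ with $|y_i-o_i|\le1$.
\end{enumerate}

Let $S_q$ be the union of the clusters that come within distance $r_0$ of $Q_q$. Call $Q_q$ \emph{$k$-good} if each of these clusters has at most $k$ points. In that case $|S_q|\le Ck$. Let $T_q\eta$ be obtained by opening all $d$ cracks through $q$ in $S_q$ to width $4$. Then $Q_q\subset\Phi(T_q\eta)$. For a function $u(y;\eta)$ defined for $y\in\Phi(\eta)$, we may thus set
\[
\wt u(q;\eta)=\int_{Q_q}u(y';T_q\eta)\,dy'.
\]
Let $\mm(dy;\eta)$ be Lebesgue measure on $\Phi(\eta)$ plus surface measure on $\pa\Phi(\eta)$. Note that $\mm(Q_q)\le C$ and $|\ka|\le C\mm$.

\begin{lemma}\label{L:crack}
There exists $C_0=C_0(d)$ with the following property. Let $k\ge1$, and let $W$ be the cube of side $C_0k$ centered at $q$. Define $\Gamma_q(\eta)=0$ if $Q_q$ is not $k$-good, and otherwise
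\[
\Gamma_q(\eta)=\int_{Q_q}|u(y;\eta)-\wt u(q;\eta)|^2\,\mm(dy;\eta)+\sum_{q'}|\wt u(q;\eta)-\wt u(q';\eta)|^2,
\]
where the sum is over nearest neighbors $q'$ with $Q_{q'}$ $k$-good. If $u$ is locally $H^1$ up to the boundary, then
\[
\int\Gamma_q\,d\lambda\le e^{C_0k}\int\lambda(d\eta)\int_{W\cap\Phi(\eta)}\Big(|\nabla_yu|^2+\sum_{x\in\eta\cap W}|\nabla_xu|^2\Big)\,dy.
\]
The inequality also holds with $\eta\setminus W$ and $|\eta\cap W|$ held fixed. If the surface part of $\mm$ is omitted, $u$ need only be locally $H^1$ in the interior.
\end{lemma}

\pf Let $y'\in Q_q$ and $s\in[3,4]$. For $y\in Q_q$ in the closure of $\Phi(\eta)$, we join $(y;\eta)$ to $(y';T_q\eta)$ in three stages.
\begin{enumerate}
\item Open all the cracks through $y$ in $S_q$ simultaneously, to width $s$.
\item Move the extra point from $y$ to $y'$.
\item For $i=1,\ldots,d$ in turn, close the $i$-th crack, and then open the $i$-th crack through $q$ to width $4$.
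\end{enumerate}
No overlap occurs, by (a)--(c). In the last stage we use $d\ge2$, so that some other crack is always open.

For $q'=q\pm e_i$, we join $(y';T_q\eta)$ to $(y'\pm e_i;T_{q'}\eta)$ as follows. Open all the cracks through $q$ in $S_{q'}\setminus S_q$ to width $4$. Close the $i$-th crack in $S_q\cup S_{q'}$, move $y'$ to $y'\pm e_i$, and reopen the $i$-th crack through $q'$. Finally, close all the cracks in $S_q\setminus S_{q'}$. In the first and last moves the moving points are far from the extra point, and in the others (c) applies.

Each path has a bounded number of linear pieces. On each piece, at most $Ck$ points move at bounded speed, and they remain in $W$ if $C_0$ is large. The squared difference of $u$ between the endpoints is thus at most $Ck\int|\nabla u|^2\,d\tau$, where $\tau$ parameterizes the path and only the moving coordinates are counted. By Jensen's inequality, it remains to show that, on each piece, the image of the measure $\mm(dy;\eta)\lambda(d\eta)\,dy'\,ds\,d\tau$ has density at most $e^{Ck}$ with respect to $dy\,\lambda(d\eta)$. (For the second path, the variables $y$ and $s$ are absent.)

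Given the current configuration, the displaced points belong to a set of at most $Ck$ points which, together with $q$, is connected by steps of bounded length. A ball of fixed radius contains boundedly many points, so there are at most $e^{Ck}$ choices for this set. There are also at most $e^{Ck}$ choices for the signs. Once these are fixed, each point of $\eta$ has been translated by a vector depending only on $s$ and $\tau$, and translations preserve $\lambda$.

The extra point is at $y$, at a translate of $y'$, or at a convex combination of $y$ and $y'$. In the last case, one coefficient is at least $1/2$. This proves the claim for the second path, and for the Lebesgue part of $\mm$. It also proves it for the surface part in stage 3, where $y$ enters only through the signs and can be integrated out.

For the surface part in stages 1 and 2, write the point touching $y$ as $y+\mathsf n$, with $|\mathsf n|=1$. The measure of this pair is $dy\,dS(\mathsf n)$. At width $r$, their relative position is $\mathsf n+r\sgn\mathsf n$. The map $(\mathsf n,r)\mapsto\mathsf n+r\sgn\mathsf n$ is injective, with Jacobian $\sum_i|\mathsf n_i|\ge1$. Integration over the width, which is $\tau$ in stage 1 and $s$ in stage 2, therefore gives the pair a bounded Lebesgue density. The preceding argument then applies. \qed

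From now on, ``good'' means $K$-good, and $\Gamma_q$ refers to $u(y;\eta)=h(\eta+y)$. If $|q|\le CL\log^2L$, the weight $z(y)\prod z(x)$ varies by at most a factor of $2$ as points move within $W$. Summing Lemma \ref{L:crack} over these $q$, and using \eqref{GNZ} and \eqref{K_def}, we get
\begin{equation}\label{Gamma_sum}
\sum_qz(q)\,\psi[\Gamma_q]\le CK^{2d}e^{C_0K}\cE\le L^\theta\cE.
\end{equation}

\section{Block estimates}\label{S:blocks}

Let $\ell$ be a power of $2$ in $[L^{1-\theta},2L^{1-\theta})$. Let $\Lambda$ be a cube centered at $0$, with side comparable to $L\log^2L$, which is tiled by dyadic cubes of side $\ell$. A \emph{block} is a dyadic subcube of one of these tiles, of side at least $1$. A \emph{partition} is a partition of $\Lambda$ into blocks.

For a block $B$, let $z_B$ be the value of $z$ at the center of its tile, and let $\zeta=z/z_B$. Then $1/2\le\zeta\le2$. Define
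\[
\ka_B=\int_B\zeta\,d\ka,\qquad w_B=\int_{B\cap\Phi}\zeta\,dy,\qquad n_B=|\om\cap B|.
\]
By \eqref{centered} and \eqref{GNZ},
\begin{equation}\label{means}
|\psi\ka_B|\le L^{-1+o(1)}|B|,\qquad\psi w_B\ge|B|/3,\qquad\psi n_B=z_B\,\psi w_B.
\end{equation}
We measure the fluctuations in $B$ by
\[
\Delta_B=\big[(\ka_B-\psi\ka_B)^2+(w_B-\psi w_B)^2+(n_B-\psi n_B)^2\big]/|B|.
\]

\begin{lemma}\label{L:quadratic}
If $\cP$ is a partition that may depend on the configuration, then
\[
\nu\Big[\sum_{B\in\cP}\Delta_B\Big]\le C\big(H+\nu[|\cP|]\big).
\]
\end{lemma}

\pf First suppose $\cP$ is deterministic. By \eqref{gamma}, adding a point in $Q_q$ changes $\ka_B$ by at most $C\sum_{q'\in B}e^{-|q-q'|/4}$. By Lemma \ref{L:static}(ii) and Young's convolution inequality,
\[
\log\psi\Big[\exp\sum_Bt_B|B|^{-1/2}(\ka_B-\psi\ka_B)\Big]\le C\sum_Bt_B^2.
\]
The same holds for $w_B$ and $n_B$. Averaging over independent Gaussians $t_B$ of small variance, and using H\"older's inequality, gives $\psi[\exp(c\sum_B\Delta_B)]\le2^{|\cP|}$.

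Recording which blocks are subdivided, in depth-first order, encodes $\cP$ by a prefix-free binary word of length at most $2|\cP|$. Hence $\sum_\cP4^{-|\cP|}\le1$. It follows that $\psi[\exp(c\sum_B\Delta_B-3|\cP|)]\le1$ for random $\cP$, and we apply the entropy inequality. \qed

Define $\cP(\eta)$ by starting from the tiles and repeatedly subdividing every block of side greater than $1$ that contains a unit cube which is not good. A cluster of $k>K$ points causes the subdivision of at most $C(1+k/r)$ blocks of side $r$. This makes $C(\log\ell+k)\le Ck$ blocks in all. Since $d\theta\le d-2+2\theta$, \eqref{Nk} gives
\begin{equation}\label{count}
\nu[|\cP|]\le|\Lambda|/\ell^d+C\nu[N_K]\le CH+L^{d-2+2\theta+o(1)}.
\end{equation}
Note that $\cP(\om-y)=\cP(\om)$ unless $y$ is in a large cluster of $\om$.

Call $B\in\cP(\eta)$ \emph{usable} if all its unit cubes are good and $w_B\ge|B|/4$. Define $\bar\ka(y;\eta)=\ka_B/w_B$ if $y$ lies in a usable block $B$, and $\bar\ka(y;\eta)=-\|\gamma\|_\infty$ otherwise. This function is bounded. The next lemma replaces $\ka$ by $\bar\ka$.

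\begin{lemma}\label{L:replace}
We have
\begin{multline*}
\psi\Big[\int_\Lambda z(y)h(\eta+y)^2\,\ka(dy;\eta)\Big]\\
\ge\nu\Big[\sum_{y\in\om\cap\Lambda}\bar\ka(y;\om-y)\Big]-L^2\cE-H-L^{d-2+\theta+o(1)}.
\end{multline*}
\end{lemma}

\pf On a block that is not usable, $\ka\ge\bar\ka1_\Phi\,dy$, because $\sigma\ge0$. By \eqref{GNZ}, it remains to bound the sum over usable blocks of $z_B|\int_Bh^2\,d\ka'|$. Here $h$ stands for $h(\eta+y)$, and
\[
\ka'=\zeta\,(\ka-\bar\ka1_\Phi\,dy).
\]
This measure satisfies $\ka'(B)=0$ and $|\ka'|\le C\mm$.

Let $\Gamma_B=\sum_{q\in B}\Gamma_q$ and $c_B=w_B^{-1}\int_{B\cap\Phi}\zeta h\,dy$. The discrete Poincar\'e inequality for $\wt h$, together with $w_B\ge|B|/4$, gives
\begin{equation}\label{poincare}
\int_B|h-c_B|^2\,d\mm\le C\ell^2\Gamma_B.
\end{equation}
For the linear term we use a multiscale Poincar\'e inequality, as in \cite{AKM}. Replacing $h$ by $\wt h$ in $\int_Bh\,d\ka'$ costs at most $C(|B|\Gamma_B)^{1/2}$. For a block $B'\subsetneq B$, let $d_{B'}$ be the average of $\wt h$ over $B'$ minus its average over the parent of $B'$. Then $\int_B\wt h\,d\ka'=\sum_{B'}d_{B'}\ka'(B')$. The sum of $|B'|d_{B'}^2$ over the blocks of side $r$ is at most $Cr^2\Gamma_B$. Also, $|\ka'(B')|\le|\ka_{B'}|+C|\ka_B||B'|/|B|$. The Cauchy--Schwarz inequality now gives
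\begin{equation}\label{multiscale}
\Big|\int_Bh\,d\ka'\Big|^2\le C(\log L)\Gamma_BR_B,\qquad R_B=|B|+\sum_{B'\subset B}r(B')^2\frac{\ka_{B'}^2}{|B'|},
\end{equation}
where $r(B')$ is the side of $B'$, and the sum includes $B'=B$.

Write $h^2=c_B^2+2c_B(h-c_B)+(h-c_B)^2$. By \eqref{poincare} and \eqref{multiscale},
\[
\Big|\int_Bh^2\,d\ka'\Big|\le\frac12L^{2-\theta}\Gamma_B+L^{\theta-2+o(1)}c_B^2R_B.
\]
By \eqref{Gamma_sum}, the first term contributes at most $L^2\cE$. For the second, Jensen's inequality and \eqref{GNZ} give
\begin{equation}\label{R_sum}
\psi\Big[\sum_Bz_Bc_B^2R_B\Big]\le4\,\nu\Big[\sum_{y\in\om\cap\Lambda}\frac{R_{B(y)}(\om-y)}{|B(y)|}\Big],
\end{equation}
where $B(y)$ is the block of $\cP(\om-y)$ containing $y$.

We always have $R_B\le C\ell^2|B|$, so the points in large clusters contribute at most $C\ell^2N_K$ to the last sum. For the other points, $B(y)\in\cP(\om)$ and $|\ka_{B'}(\om-y)-\ka_{B'}(\om)|\le C$. Using $n_B\le C|B|$ and \eqref{means}, they contribute at most
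\[
C|\Lambda|+C\sum_{B'}r(B')^2\big(\Delta_{B'}+|B'|^{-1}+L^{-2+o(1)}|B'|\big),
\]
where the sum is over all blocks. We apply Lemma \ref{L:quadratic} to the partition into blocks of side $r$, for each dyadic $r\le\ell$. Since $\sum_rr^{2-d}\le C\log L$, this and \eqref{Nk} show that \eqref{R_sum} is at most $C\ell^2H+L^{d+o(1)}$. Finally, $L^{\theta-2+o(1)}\ell^2\to0$, which completes the proof. \qed

\noindent{\bf Proof of Theorem \ref{T:entropy}.} The integral over $\Lambda^c$ contributes at most $C$ to the right-hand side of \eqref{production}. This follows from $\sigma\ge0$, \eqref{gamma}, and the exponential decay of $z$. By Lemma \ref{L:replace},
\[
H'+3L^2\cE\le H+L^{d-2+\theta+o(1)}+\nu\Big[\sum_{B\in\cP(\om)}I_B\Big],
\]
where
\[
I_B=\Big|\sum_{y\in\om\cap B}\bar\ka(y;\om-y)-z_B\ka_B(\om)\Big|\le C|B|.
\]
There are three cases. If $|B|=1$, then $I_B\le C$. If $w_B(\om)<|B|/4$, then $I_B\le C|B|\le C\Delta_B$, by \eqref{means}. Otherwise, $B$ contains no point of a large cluster, and it is usable for $\om-y$ for every $y\in\om\cap B$. Then $\bar\ka(y;\om-y)=\ka_B(\om)/w_B(\om)+O(1/|B|)$, and \eqref{means} gives
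\[
I_B\le C+\frac{|\ka_B|}{w_B}|n_B-z_Bw_B|\le C+C\Delta_B+L^{-2+o(1)}|B|.
\]
By Lemma \ref{L:quadratic} and \eqref{count}, we conclude that
\[
H'+3L^2\cE\le CH+L^{d-2+2\theta+o(1)}.
\]
Lemma \ref{L:initial} shows that $H(0)\le L^{d-2+o(1)}$. Since $2\theta<\delta$, Gronwall's inequality finishes the proof. \qed

\section{Closed fields}\label{S:closed}

To identify the diffusivity, we need to recognize the elements of $\RR^d+\cG$ by a local condition. In this section $z$ is again constant. We regard functions and fields as depending on the position of the tagged sphere by writing $\chi(y;\eta)=\chi(\tau_y\eta)$ for $y\in\Phi(\eta)$, and we use the measure $dy\,G_z(d\eta)$.

A \emph{window} is a cube $W=(-R,R)^d$, $R\in\mathbb N$. Given $\eta\setminus W$ and $m=|\eta\cap W|$, the point $y\in W$ and the $m$ points in $W$ range over an open set $\cO\subset W^{m+1}$. On $\cO$, our measure is a multiple of Lebesgue measure. We say that a bounded function $\chi$ has \emph{weak gradient} $\xi\in\cH$ if, for every window and almost every $\cO$, its distributional gradient on $\cO$ is given by $\xi$. We say that $\xi\in\cH$ is \emph{closed} if, on almost every $\cO$, it is the gradient of some $U\in H^1_{\rm loc}(\cO)$.

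All clusters are almost surely finite. The paths in the proof of Lemma \ref{L:crack} therefore join $(y;\eta)$ to $(y';\eta)$ within a large enough window, for almost all $y,y'\in\Phi(\eta)$. Since $G_z$ is ergodic, it follows that
\begin{equation}\label{irreducible}
\text{a bounded function with weak gradient $0$ is constant.}
\end{equation}

The next lemma is a version, for the tagged sphere, of Tanemura's uniqueness theorem for Dirichlet forms \cite{Ta}.

\begin{lemma}\label{L:dense}
If a bounded function $\chi$ has a weak gradient $\nabla\chi\in\cH$, then $\nabla\chi\in\cG$.
\end{lemma}

\pf Let $\phi$ be a smooth probability density supported in the unit ball, and let $u(y;\eta)=\phi(y)\chi(y;\eta)$. Consider the averaging map $u\mapsto\int u(y;\tau_{-y}\eta)\,dy$. On fields supported in $|y|\le2$, it is bounded from $L^2(dy\,dG_z)$ to $\cH$. It takes $\nabla u$ to $\nabla\chi$, and it takes gradients of local Lipschitz functions into $\cG$. Since $\cG$ is weakly closed, it suffices to approximate $u$ in $L^2$ by local Lipschitz functions, supported in $|y|\le2$, whose gradients stay bounded in $L^2$.

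We will twice use the following consequence of the Cauchy--Schwarz inequality. If a probability measure depends on a vector parameter, with Fisher information matrix at most $C$ times the identity, then
\begin{equation}\label{CR}
|\nabla E[u]|\le E|\nabla u|+C(E[u^2])^{1/2}.
\end{equation}

Fix $R\ge1$, and form a random graph on $\eta$ and one extra vertex $*$. Independently, join $x$ to $x'$ with probability $\vartheta(|x-x'|)$, and join $x$ to $*$ with probability $\vartheta((|x|-R)_+)$. Let $S\subset\eta$ be the set of points connected to $*$, which is almost surely finite. Define
\[
b_S(x')=\big(1-\vartheta((|x'|-R)_+)\big)\prod_{x\in S}\big(1-\vartheta(|x-x'|)\big).
\]
This vanishes within distance $2$ of $S$. By iterating \eqref{GNZ}, we see that $\eta\setminus S$ has law $G_{zb_S}$ given $S$, and that the density of $S$ with respect to $\lambda$ is
\[
\pi(S)=z^{|S|}\,P(S\cup\{*\}\text{ is connected})\;G_z\Big[\prod_{x'\in\eta}b_S(x')\Big].
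\]

Let $u_R(y;S)=G_{zb_S}[u(y;S\cup\cdot)]$. Since $S$ contains all the points within distance $R$ of the origin, martingale convergence shows that $u_R\to u$ in $L^2$. The score of $G_{zb_S}$ in a direction $(\alpha_x)_{x\in S}$ is the centered sum over the points of $\ph=\sum_x\alpha_x\cdot\nabla_x\log b_S$. By Lemma \ref{L:static}(iv) and $|\vartheta'|^2\le C(1-\vartheta)$, its variance is at most $C\int\ph^2b_S\le C\sum_x|\alpha_x|^2$. Thus \eqref{CR} gives $\|\nabla u_R\|_2\le\|\nabla u\|_2+C\|u\|_2$, uniformly in $R$.

Next, we approximate $u_R$ in $H^1(dy\,\pi\,d\lambda)$ by Lipschitz functions $u_R'$ that vanish for large $|S|$. It is enough to do this for each fixed value of $|S|$. There, $\pi$ is the restriction of a smooth nonnegative function of compact support, so $\sqrt\pi$ is Lipschitz. Multiply $u_R$ by $1\wedge(\sqrt\pi/\epsilon-1)_+$. Since $u_R$ is bounded, the gradient of this cutoff costs at most a constant times the volume of $\{\epsilon<\sqrt\pi<2\epsilon\}$, which tends to $0$. The product lies in the unweighted space $H^1$ of a Lipschitz domain, where smooth functions are dense.

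Finally, average $u'_R(y;S)$ over the edges, with $\eta$ fixed. The result is local, because $|S|$ is bounded on the support of $u_R'$, and it is Lipschitz. It is at least as close to $u$ in $L^2$ as $u'_R$ is. The edges are independent, each point affects boundedly many of them, and $|\vartheta'|^2\le C\vartheta(1-\vartheta)$. Hence \eqref{CR} applies again, and bounds the gradient uniformly in $R$. \qed

\begin{prop}\label{P:closed}
Every closed field belongs to $\RR^d+\cG$.
\end{prop}

\pf Let $\xi$ be closed, and let $U$ be a potential in a window. The differences
\[
c(y,y';\eta)=U(y;\eta)-U(y';\eta),\qquad\wt c(q,q';\eta)=\wt U(q;\eta)-\wt U(q';\eta)
\]
do not depend on the potential or the window, once the window contains the connecting paths. They are additive and covariant under translations.

By Lemma \ref{L:crack}, the second moment of $\wt c(e_i,0)$ on the event that both cubes are $k$-good is at most $Ck^de^{C_0k}\|\xi\|^2$. The complementary event has probability at most $Ce^{-Ak}$. Since $A>C_0$, it follows that $\wt c(e_i,0)$ is integrable. Call its mean $\bp_i$. The ergodic theorem, applied along each axis in turn, gives $G_z|\wt c(q,0)-\bp\cdot q|=o(|q|)$. For $y\in Q_q\cap\Phi$, the difference $U(y)-\wt U(q)$ is finite, and its law does not depend on $q$. Thus, if $y'$ is uniform in the ball of radius $R$, then on $\{y'\in\Phi\}$,
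\begin{equation}\label{sublinear}
R^{-1}\big(c(0,y')+\bp\cdot y'\big)\to0\quad\text{in probability under }G_z^0.
\end{equation}

Fix $\epsilon>0$. Let $\phi_R=R^{-d}\phi(\cdot/R)$, with $\phi$ as above, and let $w(y';\eta)=1-\vartheta(\dist(y',\eta))$. Choose a smooth function $\mathsf T$ with $0\le\mathsf T'\le1$, $|\mathsf T|\le2\epsilon R$, and $\mathsf T(s)=s$ for $|s|\le\epsilon R$. Define
\[
\chi_R(y;\eta)=\int\phi_R(y'-y)\,w(y';\eta)\,\mathsf T\big(c(y,y';\eta)-\bp\cdot(y-y')\big)\,dy'.
\]
This is a bounded function of $\tau_y\eta$. By the chain rule, it has the weak gradient
\[
\nabla\chi_R=\alpha_R(\xi-\bp)-\xi^R+\mathsf e^R,
\]
where, at $y=0$,
\[
\alpha_R=\int\phi_Rw\mathsf T'\,dy',\qquad\xi^R_0=0,\qquad\xi^R_x=\int\phi_Rw\mathsf T'\,\xi_x(y';\eta)\,dy',
\]
and $\mathsf e^R$ contains the derivatives of $\phi_R$ and $w$.

The tagged component of $\mathsf e^R$ is at most $C\epsilon$. It has at most $CR^d$ other nonzero components, each at most $C\epsilon R^{1-d}$. Since $d\ge2$, we get $\|\mathsf e^R\|\le C\epsilon$. By Jensen's inequality and translation invariance, $\|\xi^R\|\le\|\xi\|$ and
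\[
G_z^0\Big[\sum_{|x|\le r}|\xi^R_x|^2\Big]\le C(r/R)^d\|\xi\|^2.
\]
Hence $\xi^R\to0$ weakly. By \eqref{sublinear} and the ergodic theorem, $\alpha_R\to G_z[w]>0$, boundedly and in probability. Since $\nabla\chi_R\in\cG$ by Lemma \ref{L:dense}, we conclude that $\dist(\xi-\bp,\cG)\le C\epsilon$. Now let $\epsilon\to0$. \qed

\section{Tightness and finite-dimensional distributions}\label{S:fdd}

\begin{lemma}\label{L:tight}
The laws of $Y_1$ are tight in $C[0,T]$.
\end{lemma}

\pf Let $\mathbf Q$ be the reversible $\sigma$-finite law of $X$ on $[0,T]$ started from Lebesgue measure. Let $B_i$ be the standard Brownian motions driving $X$, and let $\widehat B_i$ be those driving $X(T-\cdot)$ under $\mathbf Q$. The reflection terms cancel in the forward-backward decomposition of Lyons and Zheng (\cite{FOT}, Section 5.7), which reads
\[
Y_i(t)-Y_i(0)=\big(B_i(t)+\widehat B_i(T-t)-\widehat B_i(T)\big)/\sqrt2.
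\]
Our process has law $\mathbf P=f_0(X(0))\mathbf Q$. Under $\mathbf P$, the process $B_1$ is a Brownian motion, and $Y_1(0)$ is tight by Theorem \ref{T:density}.

Under $\widehat{\mathbf P}=f_T(X(T))\mathbf Q$, the $\widehat B_i$ are iid Brownian motions. The entropy of $\mathbf P$ relative to $\widehat{\mathbf P}$ is
\[
\int f_0\log f_0-\int f_T\log f_T\le H(0)-\nu_T\Big[\sum_x\log z_T(x)\Big]+\int z_T.
\]
By the entropy inequality, the middle term is at most $2H(T)+2\int z_T^{1/2}$, so the total is at most $Cn$. By superadditivity and exchangeability, the law of $\widehat B_1$ under $\mathbf P$ has bounded entropy relative to Wiener measure. It is therefore tight. \qed

\noindent{\bf Proof of Theorem \ref{T:main}.} Let $Y=(Y_1,\ldots,Y_k)$, and pass to a subsequence along which $Y$ converges in law to a continuous process $Z$ in $\RR^{dk}$. By Corollary \ref{C:loceq} and exchangeability, $Z(t)$ has density $(\rho/M)^{\otimes k}$.

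Fix $s<T$, and let $\Theta$ be a continuous function of the path on $[0,s]$, with values in $[0,1]$. We will show that
\begin{equation}\label{goal}
\bar g(t,x)=E[\Theta(Z)\mid Z(t)=x]\quad\text{solves \eqref{forward_k} on }[s,T],
\end{equation}
with a bound on the energy that does not depend on $\Theta$. By approximation, \eqref{goal} then holds for all bounded measurable $\Theta$. By Lemma \ref{L:unique}, $\bar g(t,\cdot)$ is determined by $\bar g(s,\cdot)$. Hence $Z$ is Markov, and its law does not depend on the subsequence. Products of solutions of \eqref{forward} solve \eqref{forward_k}, so the components of $Z$ are independent. Thus \eqref{goal} implies the theorem.

\medskip
\noindent\emph{Step 1: a two-scale limit.} Let $g_t(x)=E[\Theta(Y)\mid X(t)=x]$ for $t\ge s$. Both $f$ and $gf$ solve the Neumann heat equation. Differentiating $\int g^2f$ gives
\begin{equation}\label{energy}
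\int_s^TE|L\nabla g_t|^2\,dt\le1/2,
\end{equation}
where the gradient is in all $dn$ variables. By Theorem \ref{T:entropy} and exchangeability, for each $r$,
\begin{equation}\label{velocity}
\int_0^TE\sum_{i:|X_i-X_1|\le r}|L\nabla_i\log f_t-\nabla\mu(t,Y_1)|^2\,dt\to0.
\end{equation}
Here we used the boundedness of $\nabla^2\mu$, and the fact that each sphere has boundedly many neighbors within distance $r$.

By Corollary \ref{C:loceq}, the law of $(t,Y(t),\eta_1(t))$ converges to
\[
\Pi(dt,dx,d\eta)=dt\,(\rho/M)^{\otimes k}(t,x)\,dx\;G^0_{\exp\mu(t,x_1)}(d\eta),
\]
when tested against $\ph(t,x)\chi(\eta)$ with $\ph\in C_c$ and $\chi$ bounded, measurable and local. Call a field $V$ \emph{local} if it is bounded, depends only on the points in some ball, and vanishes at the points outside that ball. We regard $V(\eta_1)$ as a vector field on $\Omega_n$, with $V_0$ attached to $X_1$.

We now take two-scale limits in the sense of \cite{Al}. By \eqref{energy} and the Riesz representation theorem, along a further subsequence there exist $g^*(t,x,\eta)\in[0,1]$ and a field $\xi(t,x,\eta)$ with $\int|\xi|^2\,d\Pi\le1/2$ such that
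\[
\int_s^TE[\ph\chi g]\,dt\to\int\ph\chi g^*\,d\Pi,\qquad\int_s^TE[\ph V\cdot L\nabla g]\,dt\to\int\ph V\cdot\xi\,d\Pi,
\]
for all such $\ph$ and $\chi$ and all local $V$.

Let $\ph$ be smooth. If $V$ has bounded divergence on $\Omega_n$, and its component at a sphere vanishes when that sphere is near contact, then integration by parts gives
\begin{equation}\label{parts}
E[\ph V\cdot L\nabla g]=-E\big[g\,(L\ph\dv V+\nabla_1\ph\cdot V_0+\ph V\cdot L\nabla\log f)\big]+O(1/n).
\end{equation}
The error comes from the event that one of $X_2,\ldots,X_k$ is near $X_1$, and it is absent if $V$ moves only $X_1$. By \eqref{velocity}, we may replace $V\cdot L\nabla\log f$ in the limit by $\nabla\mu(t,x_1)\cdot(V_0+\sum_xV_x)$.

\medskip
\noindent\emph{Step 2: $g^*=\bar g$, and $\xi$ is closed.} Take a window $W$ and a smooth compactly supported vector field on $W^{m+1}$ that is symmetric in the last $m$ points. Multiply it by the indicator of a local event for $\eta\setminus W$ on which its support lies in $\cO$. Averaging over translations, as in Lemma \ref{L:dense}, produces a local field $V$ to which \eqref{parts} applies. Countably many such fields suffice for the conclusions below, which therefore hold for almost every $(t,x)$.

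Dividing \eqref{parts} by $L$ gives $\int\ph g^*\dv V\,d\Pi=0$. Thus $g^*(t,x,\cdot)$ has weak gradient $0$. By \eqref{irreducible}, it does not depend on $\eta$, and so $g^*=\bar g$.

Now suppose that the field on $W^{m+1}$ has zero divergence. Then each of its components has integral zero, so $V_0$ and $\sum_xV_x$ have mean zero under $G_z^0$. Since $\bar g$ does not depend on $\eta$, \eqref{parts} gives $\int\ph V\cdot\xi\,d\Pi=0$. By de Rham's theorem, $\xi(t,x,\cdot)$ is closed. By Proposition \ref{P:closed}, $\xi(t,x,\cdot)\in\bp(t,x)+\cG$ for some vector $\bp(t,x)$.

\medskip
\noindent\emph{Step 3: $\bp=\nabla_1\bar g$.} Truncate the field of Lemma \ref{L:flux} by setting
\[
J^l(y;\eta)=e+\sum_{|S|\le l}J_S(y)-\sum_{|S|>l}\vartheta(\dist(y,S))\,e.
\]
This is a local field which vanishes near contact. Its divergence is bounded by $C$, and vanishes unless $y$ is within distance $3$ of a cluster of more than $l$ points. By \eqref{Nk} and Theorem \ref{T:entropy}, the probability that $X_1(t)$ is in a cluster of more than $l$ points is at most $C(L^{\delta-2}+e^{-Al})$. Therefore
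\[
L\,E|\dv J^K|\le CL^{\delta-1}\to0,\qquad E|J^K-J^l|^2\le C\sum_{j=l}^Kj^{2d}(L^{\delta-2}+e^{-Aj}).
\]
We apply \eqref{parts} to $J^K$, replace $J^K$ by $J^l$ in the remaining terms, and let $L\to\infty$ and then $l\to\infty$. With $z=e^{\mu(t,x_1)}$ and $\rho=\rho(t,x_1)$, Lemma \ref{L:flux} gives
\[
\int\ph\,J\cdot\xi\,d\Pi=-\int\bar g\,\frac z\rho\,e\cdot(\nabla_1\ph+\ph\nabla\mu)\,d\Pi=-\int\frac{\bar g}\rho\,e\cdot\nabla_1(z\ph)\,d\Pi.
\]
This says that $e\cdot\nabla_1\bar g=(\rho/z)\langle J,\xi\rangle$ in the sense of distributions. In particular, $\iint\rho^{\otimes k}|\nabla_1\bar g|^2\le C$. Since $J\perp\cG$, the right-hand side equals $e\cdot\bp$.

\medskip
\noindent\emph{Step 4: the equation.} For bounded Lipschitz $U(t,x)$ on $[s,T]\times\Omega_n$ with $U(T,\cdot)=0$, the heat equation for $gf$ gives
\begin{equation}\label{weak}
E[g_sU_s]+\int_s^TE[g\,\pa_tU]\,dt=\int_s^TE\big[L\nabla U\cdot(L\nabla g+gL\nabla\log f)\big]\,dt.
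\end{equation}
First take $U=L^{-1}\ph(t,Y)\chi(\eta_1)$, where $\chi$ is a test function. The left-hand side tends to $0$, and $L\nabla U=\ph\nabla\chi+O(1/L)$. The components of $\nabla\chi$ sum to zero, so \eqref{velocity} removes the term containing $\log f$. Hence $\int\ph\nabla\chi\cdot\xi\,d\Pi=0$. That is, $\xi\perp\cG$ for almost every $(t,x)$. By \eqref{projection} and Step 3,
\[
G_z^0[\xi_0]=a(t,x_1)\nabla_1\bar g.
\]
The same argument applies to each of $X_2,\ldots,X_k$. Finally, take $U=\ph(t,Y)$ in \eqref{weak}. In the limit we obtain
\begin{multline*}
\int\rho^{\otimes k}\bar g\ph\Big|_{t=s}+\int_s^T\!\!\int\rho^{\otimes k}\bar g\,\pa_t\ph\\
=\sum_{i=1}^k\int_s^T\!\!\int\rho^{\otimes k}\,\nabla_i\ph\cdot\big(a(t,x_i)\nabla_i\bar g+\bar g\nabla\mu(t,x_i)\big),
\end{multline*}
which is \eqref{goal}. \qed

\appendix
\section{Appendix}

We give here the proofs that were postponed. The first uses the maximum principle for tensors, with a varying test vector as in Andrews \cite{An}.

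\medskip
\noindent{\bf Proof of Lemma \ref{L:pde}.} Both $D'$ and $D''$ equal $vz+O(z^2)$. For $z\le z_*$, we therefore have $D'\ge0$, $D''\le2vz$, and $2DD''\ge(D')^2$. Extend $D$ to a smooth function on $\RR$ that is bounded above and away from zero.

Suppose first that $\mu_0$ is also Lipschitz. The equation for $\mu-\mu_0$ is uniformly parabolic, with quadratic growth in the gradient. By \cite{LSU}, Theorem V.8.1, and Schauder estimates, it has a solution that is bounded on $[0,T]\times\RR^d$ together with all its derivatives. Comparison with constants gives $e^\mu\le z_*$. Comparison with the solutions $C-c\,e\cdot x+c^2t$, $|e|=1$, gives $\mu\le C-c|x|$.

To prove concavity, let $\beta=\epsilon e^{C_1t}(1+|x|^2)^{1/2}$ and $N=\beta I-\nabra^2\mu$. Suppose that $N$ first has a null vector, say $e_1$, at $(t,x)$. We use subscripts on $\mu$ and $\beta$ for derivatives. At this point, $\mu_{11}=\beta$ and $\pa_t\mu_{11}\ge C_1\beta$. For any $r\in\RR$, the quadratic form of $N(t,x')$ on the vector $e_1+r(x'-x)$ has a minimum at $x'=x$. Thus $\nabla\mu_{11}=\nabla\beta$ and
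\[
\Delta\mu_{11}\le\Delta\beta+4r(\beta_1-\Delta\mu_1)+2r^2\tr N.
\]
Differentiating \eqref{mu_eq} twice gives
\[
\pa_t\mu_{11}=D\Delta\mu_{11}+2D'\mu_1\Delta\mu_1+(D''\mu_1^2+D'\mu_{11})\Delta\mu+2\nabla\mu\cdot\nabla\mu_{11}+2|\nabla\mu_1|^2.
\]
Take $r=D'\mu_1/(2D)$, which cancels $\Delta\mu_1$. Using $\Delta\mu=d\beta-\tr N$ and $|\nabla\mu_1|=\beta$, we get
\[
\pa_t\mu_{11}\le C\beta-\big(D''-(D')^2/(2D)\big)\mu_1^2\tr N\le C\beta,
\]
where $C$ does not depend on $C_1$ or $\epsilon$. This is a contradiction if $C_1>C$. Letting $\epsilon\to0$ proves concavity.

Next, $w=-\Delta\mu\ge0$ satisfies
\[
\pa_tw=D\Delta w+2(1+D')\nabla\mu\cdot\nabla w+D''|\nabla\mu|^2w-D'w^2-2|\nabla^2\mu|^2.
\]
Let $m(t)=\sup w(t,\cdot)$. Since $\nabla^2\mu\ge-mI$, we have $|\nabla\mu|^2\le2m(\log z_*-\mu)$. Hence $D''|\nabla\mu|^2\le2vz_*m\le m/d$. Since $|\nabla^2\mu|^2\ge w^2/d$, the maximum principle shows that $m$ is nonincreasing. This bounds $\nabla^2\mu$. It follows that $\pa_t\mu\ge-C$, and then that $|\nabla\mu|\le C(1+|x|)$. The coefficient $D(\mu)$ is now uniformly Lipschitz. Local $L^p$ and Schauder estimates for the differentiated equation give the polynomial bound on $\nabla^3\mu$.

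For general $\mu_0$, apply this to $\sup_y(\mu_0(y)-j|x-y|)$, mollified at scale $1/j$. These functions are concave and Lipschitz. They obey the same upper bounds and Hessian bounds as $\mu_0$, uniformly for large $j$, and they converge to $\mu_0$ locally in $C^\infty$. The estimates above do not involve the Lipschitz constant, so a subsequence of the solutions converges to the required solution. \qed

\noindent{\bf Proof of Lemma \ref{L:static}.} (i) Use common birth attempts and common deaths. Each discrepancy dies at rate $1$. A new one is born at $u$ at rate at most $|z-z'|(u)$, plus $z_*$ if there is a discrepancy within distance $1$ of $u$. If $evz_*\le1/2$, then
\[
\frac d{ds}EV_x\le-\frac12EV_x+\int|z-z'|(u)e^{-|u-x|}\,du.
\]
This proves the first claim, and letting $s\to\infty$ proves the second.

(ii) Reveal the unit cubes one at a time. Given the revealed cubes, the remainder is a Gibbs measure whose activity is $z$ restricted to the unrevealed free region. Two possible contents of $Q_q$ give activities that differ only within distance $1$ of $Q_q$. By (i), the corresponding martingale increment of $F$ is at most $C\sum_{q'}e^{-|q-q'|}\delta_{q'}$. Now apply the Azuma--Hoeffding and Young inequalities.

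(iii) By \eqref{GNZ}, the correlation functions are at most $\prod z(x_i)$. Bound $e^{N_k}$ by the sum of $\prod_Se^{|S|}$ over all families of disjoint connected subsets $S\subset\om$ with $|S|>k$. Counting spanning trees gives
\[
\log G_z[e^{N_k}]\le\sum_{m>k}e^m\frac{m^{m-2}}{m!}(z_*vr_0^d)^{m-1}\int z\le e^{-Ak}\int z.
\]
The same count, with one point restricted to $U$, gives the second claim.

(iv) Conditioning on $x\in\Phi$ sets the activity to zero on a unit ball. By (i), the events $\{x\in\Phi\}$ and $\{x'\in\Phi\}$ therefore have covariance at most $Ce^{-|x-x'|}$ in absolute value. By \eqref{GNZ}, the variance is at most
\[
\int\ph^2z+C\iint|\ph z|(x)\,|\ph z|(x')\,e^{-|x-x'|}\,dx\,dx'\le C\int\ph^2z.
\]
Conditioning on the configuration in a bounded set changes the activity only near that set, so (i) also gives mixing. \qed

Finally, we estimate the cost of fixing the number of spheres. The convexity argument is due to Ginibre \cite{Gi}.

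\begin{lemma}\label{L:initial}
We have $H(0)\le L^{d-2+o(1)}$.
\end{lemma}

\pf Let $\pi_m=\psi_0(|\om|=m)$, so that $H(0)=-\log\pi_n$. Let $I(\om)=\int_{\Phi(\om)}z_0$. Then
\[
r_m:=(m+1)\pi_{m+1}/\pi_m=\psi_0[I\mid|\om|=m].
\]
Inserting two points gives
\[
r_mr_{m+1}\ge\psi_0[I^2-vz_*I\mid|\om|=m]\ge r_m^2-vz_*r_m.
\]
For $m\le2n$, the excluded volume is at most $2MvL^d$. Since $e^{\mu_0}$ is positive and continuous, this implies $r_m\ge cn$. The second differences of $\log\pi_m$ are therefore at least $-C/n$ for $n/2\le m\le2n$.

By \eqref{GNZ} and Lemma \ref{L:static}, $|\om|$ has mean $n+O(L^{d-1+o(1)})$ and variance at most $Cn$. There is thus an $m$ with $|m-n|\le L^{d-1+o(1)}$ and $\pi_m\ge cn^{-1/2}$. Hence
\[
\log\pi_n\ge2\log\pi_m-\log\pi_{2m-n}-C(m-n)^2/n\ge-L^{d-2+o(1)},
\]
which completes the proof. \qed

\begin{thebibliography}{99}
\bibitem{Al} G. Allaire. Homogenization and two-scale convergence. \emph{SIAM J. Math. Anal.} 23 (1992).
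\bibitem{An} B. Andrews. Pinching estimates and motion of hypersurfaces by curvature functions. \emph{J. Reine Angew. Math.} 608 (2007).
\bibitem{AKM} S. Armstrong, T. Kuusi and J.-C. Mourrat. \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity}. Springer, 2019.
\bibitem{BC} M. Bruna and S. J. Chapman. Excluded-volume effects in the diffusion of hard spheres. \emph{Phys. Rev. E} 85 (2012).
\bibitem{FFG} P. A. Ferrari, R. Fern\'andez and N. L. Garcia. Perfect simulation for interacting point processes, loss networks and Ising models. \emph{Stochastic Process. Appl.} 102 (2002).
\bibitem{FOT} M. Fukushima, Y. Oshima and M. Takeda. \emph{Dirichlet Forms and Symmetric Markov Processes}. De Gruyter, second edition, 2011.
\bibitem{GNP} N. Gavish, P. Nyquist and M. Peletier. Large deviations and gradient flows for the Brownian one-dimensional hard-rod system. arXiv:1909.02054.
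\bibitem{Gi} J. Ginibre. Rigorous lower bound on the compressibility of a classical system. \emph{Phys. Lett. A} 24 (1967).
\bibitem{GVB} A. Grabsch, D. Venturelli and O. B\'enichou. Macroscopic fluctuation theory of interacting Brownian particles. arXiv:2512.15569.
\bibitem{Gr} I. Grigorescu. Self-diffusion for Brownian motions with local interaction. \emph{Ann. Probab.} 27 (1999).
\bibitem{Ha} T. E. Harris. Diffusion with ``collisions'' between particles. \emph{J. Appl. Probab.} 2 (1965).
\bibitem{JLS} M. Jara, C. Landim and S. Sethuraman. Nonequilibrium fluctuations for a tagged particle in mean-zero one-dimensional zero-range processes. \emph{Probab. Theory Related Fields} 145 (2009).
\bibitem{JM} M. Jara and O. Menezes. Non-equilibrium fluctuations of interacting particle systems. arXiv:1810.09526.
\bibitem{Ka} M. Kahle. Sparse locally-jammed disk packings. \emph{Ann. Comb.} 16 (2012).
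\bibitem{KV} C. Kipnis and S. R. S. Varadhan. Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. \emph{Comm. Math. Phys.} 104 (1986).
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva. \emph{Linear and Quasilinear Equations of Parabolic Type}. AMS, 1968.
\bibitem{LS} C. Landim and S. Sethuraman. Non-equilibrium fluctuations of gradient exclusion processes in dimension $d\le3$. arXiv:2609.37897.
\bibitem{Os1} H. Osada. An invariance principle for Markov processes and Brownian particles with singular interaction. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 34 (1998).
\bibitem{Os2} H. Osada. Positivity of the self-diffusion matrix of interacting Brownian particles with hard core. \emph{Probab. Theory Related Fields} 112 (1998).
\bibitem{Qu} J. Quastel. Diffusion of color in the simple exclusion process. \emph{Comm. Pure Appl. Math.} 45 (1992).
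\bibitem{Re} F. Rezakhanlou. Propagation of chaos for symmetric simple exclusions. \emph{Comm. Pure Appl. Math.} 47 (1994).
\bibitem{Ro} H. Rost. Diffusion de sph\`eres dures dans la droite r\'eelle: comportement macroscopique et \'equilibre local. \emph{S\'eminaire de Probabilit\'es XVIII}, 1984.
\bibitem{Ru} D. Ruelle. \emph{Statistical Mechanics: Rigorous Results}. Benjamin, 1969.
\bibitem{ST} Y. Saisho and H. Tanaka. Stochastic differential equations for mutually reflecting Brownian balls. \emph{Osaka J. Math.} 23 (1986).
\bibitem{Sw} J. Swanson. Fluctuations of the empirical quantiles of independent Brownian motions. \emph{Stochastic Process. Appl.} 121 (2011).
\bibitem{Ta} H. Tanemura. Uniqueness of Dirichlet forms associated with systems of infinitely many Brownian balls in $\RR^d$. \emph{Probab. Theory Related Fields} 109 (1997).
\bibitem{Uc} K. Uchiyama. Pressure in classical statistical mechanics and interacting Brownian particles in multi-dimensions. \emph{Ann. Henri Poincar\'e} 1 (2000).
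\bibitem{Va} S. R. S. Varadhan. Scaling limits for interacting diffusions. \emph{Comm. Math. Phys.} 135 (1991).
\bibitem{Ya} H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models. \emph{Lett. Math. Phys.} 22 (1991).
\end{thebibliography}

\end{document}
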